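\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\G}{\mathbb G}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\mint}{\mathop{\rlap{$\,-$}\!\int}\nolimits}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title{The gap bound for Schauder theory in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every Carnot group, bounded minimizers of nonuniformly elliptic integrals with $(p,q)$-growth and $\alpha$-H\"older coefficients have H\"older continuous horizontal gradient when $q-p$ is small. For doubling, uniformly convex integrands the condition $q-p<\alpha p/q$ suffices, whatever the group. The factor $p/q$ is needed: the Euclidean condition $q<p+\alpha$ allows discontinuous minimizers.
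\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper establishes Schauder theory for nonuniformly elliptic variational integrals in Carnot groups, and shows that the gap condition governing it is not the Euclidean one. We study
\begin{equation}\label{fun}
\F(w,\Omega):=\int_\Omega F(x,Xw)\,dx ,
\end{equation}
where $Xw$ is the horizontal gradient and $|z|^p\lesssim F(x,z)\lesssim|z|^q$ for large $|z|$. The dependence on $x$ is only $\alpha$-H\"older for the Carnot--Carath\'eodory distance. A model is
\begin{equation}\label{model}
F(x,z)=|z|^p+\sum_{i}a_i(x)|S_iz|^{q_i},\qquad 0\le a_i\in C^{0,\alpha},\quad p\le q_i\le q,
\end{equation}
with arbitrary matrices $S_i$. If some $S_i$ is singular, the ellipticity ratio can be unbounded even after $x$ has been frozen.

In $\R^n$ the theory of such integrals goes back to Marcellini \cite{Mar}. Gradient bounds with H\"older coefficients were obtained by De Filippis \& Mingione \cite{DM1}, who later reached the range $q/p<1+\alpha/n$ \cite{DM2}; see \cite{DDH} for nearly linear growth. For bounded minimizers the relevant condition is free of the dimension and reads $q\le p+\alpha$. It is sufficient for double phase integrals \cite{CoM,BCM}, and it cannot be relaxed \cite{ELM,FMM,BDS}.

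In non-commutative groups the available gradient bounds concern uniformly elliptic problems. Capogna \cite{Ca} treated quadratic growth in every step. The $p$-Laplacian in the Heisenberg group was settled by Zhong \cite{Zho} and Mukherjee \& Zhong \cite{MZ}, after \cite{Do,MZZ} and other works. Citti \& Mukherjee \cite{CiM} covered step two. For H\"older coefficients with $p$-growth see \cite{MS}, and for Orlicz growth see \cite{Mu}. Nonstandard growth in Carnot--Carath\'eodory spaces is considered in \cite{GP}. We know of no gradient bound for pointwise nonuniformly elliptic integrals with H\"older coefficients, even in the first Heisenberg group. In higher step the published results restrict $p$ \cite{DoM}, see also the introduction of \cite{Ga}, so there is no reference theory to perturb from. Our proofs need none.

We show that bounded minimizers of integrals like \eqref{model} are Lipschitz in every Carnot group when
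\begin{equation}\label{gap}
q-p<\alpha\,\frac pq .
\end{equation}
We also show that the right-hand side of \eqref{gap} cannot be moved any fixed fraction of the way towards the Euclidean value $\alpha$. For the full class of Marcellini we obtain a smaller explicit gap, depending on the step.

The main obstacle is that the horizontal gradient measures right translations, whereas the symmetries of the problem are left translations. As a result $|Xu|$ is not a subsolution, and the Bernstein technique behind \cite{DM1,DM2} is unavailable. The argument has four parts.
\begin{itemize}
\item From \cite{DM1} we take two devices. One normalizes the problem by the supremum of the gradient and tracks the resulting constants. The other estimates differences of size $r$, on level sets, inside balls of radius $r^{1-\eta}$.
\item These lead to a midpoint inequality: up to a small error, an increment along $g$ is at most half of some increment along $g^2$. It plays the role of concavity in the Ishii--Lions method \cite{IL}. We apply it one layer at a time, starting from the centre. This order, and the use of second differences, are familiar from \cite{Ca,Do}.
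\item To reach \eqref{gap} we lift to a free group, as in \cite{RS}. There an automorphism makes a sublevel set of $F$ round. Its unit ball is mapped to a set of diameter at most about $\lambda^{-1/q}$ at energy level $\lambda$. On such a set $F$ varies by $\lambda^{q/p-\alpha/q}$, and this is smaller than $\lambda$ exactly under \eqref{gap}.
\item The counterexample follows the two-cone scheme of Zhikov \cite{Zhi}, with a fractal singular set as in \cite{FMM,BDS}. The new point is that commutators of a soft direction with stiff ones let a H\"older coefficient be much larger on the cones than is possible in $\R^n$.
\end{itemize}

\section{Results}

\subsection{Basic notation}
Let $\G$ be a Carnot group of step $k$ and homogeneous dimension $Q$, with Lie algebra $V_1\oplus\dots\oplus V_k$. We fix an orthonormal basis $X=(X_1,\dots,X_m)$ of $V_1$ and write $d$ for the Carnot--Carath\'eodory distance. Balls, Sobolev spaces and H\"older classes refer to $X$ and $d$, and $\Omega\subset\G$ is open.

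Let $1<p\le q$, $\alpha\in(0,1]$ and $L\ge1$. Throughout, $F\colon\Omega\times\R^m\to[0,\infty)$ is convex in $z$ and satisfies
\begin{equation}\label{A}
\begin{cases}
F(x,0)=0,\qquad L^{-1}|z|^p-L\le F(x,z)\le L(1+|z|^q),\\
|F(x,z)-F(x',z)|\le L\,d(x,x')^\alpha(1+|z|^q).
\end{cases}
\end{equation}
\begin{definition}
A function $u\in W^{1,1}_{\rm loc}(\Omega)$ is a \emph{minimizer} if $\F(u,U)<\infty$ and $\F(u,U)\le\F(w,U)$ for every open $U\Subset\Omega$ and every $w\in u+W^{1,1}_0(U)$.
\end{definition}
Omitting $x$, put $\D F(z,z'):=F(z)+F(z')-2F(\frac{z+z'}2)$. We use two structure conditions. The first is doubling together with uniform convexity of power type: for some $s\ge2$,
\begin{equation}\label{U}
F(\pm2z)\le LF(z),\qquad F(z-z')^s\le L\,\D F(z,z')\,[F(z)+F(z')]^{s-1}.
\end{equation}
The second is $(p,q)$-ellipticity: $F(x,\cdot)\in C^1(\R^m)\cap C^2(\R^m\setminus\{0\})$ and
\begin{equation}\label{E}
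L^{-1}H^{\frac{p-2}2}|\xi|^2\le\partial_{zz}F(x,z)\xi\cdot\xi\le L\big(H^{\frac{p-2}2}+H^{\frac{q-2}2}\big)|\xi|^2,
\end{equation}
where $H:=\mu^2+|z|^2$ and $\mu\in[0,1]$. The model \eqref{model} satisfies \eqref{A} and \eqref{U} (Lemma \ref{stable}), and also \eqref{E} if all $q_i\ge2$.

\subsection{Schauder estimates}
\begin{theorem}\label{t1}
Let $u$ be a locally bounded minimizer of \eqref{fun}, under assumptions \eqref{A}, \eqref{U} and \eqref{gap}. Then $Xu\in L^\infty_{\rm loc}(\Omega)$, and
\begin{equation}\label{est}
\|Xu\|_{L^\infty(B_{R/2})}\le c\left(\frac{1+\|u\|_{L^\infty(B_{2R})}}{R}\right)^{\chi}
\end{equation}
whenever $B_{2R}\Subset\Omega$ and $R\le1$. Here $c,\chi$ depend on $m,k,p,q,\alpha,s,L$. If \eqref{E} also holds, then $Xu$ is locally H\"older continuous.
\end{theorem}

\begin{theorem}\label{t2}
Let $u$ be a locally bounded minimizer of \eqref{fun}, under assumptions \eqref{A}, \eqref{E} and
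\begin{equation}\label{gap2}
q-p<\frac{\alpha}{(\max\{p,2\}+2)^{k-1}} .
\end{equation}
Then $Xu$ is locally H\"older continuous, and \eqref{est} holds with $c,\chi$ depending on $\G,p,q,\alpha,L$.
\end{theorem}

Neither theorem assumes the absence of the Lavrentiev phenomenon. The case $p=q$ is included in both.

\subsection{Failure of the Euclidean bound}
\begin{theorem}\label{t3}
Let $N\ge2$ be an integer, $\alpha\in(0,1]$, $q\ge4N^2$ and $p>1$, with
\begin{equation}\label{gap3}
q-p>\alpha\left[\frac1N+\Big(1-\frac1N\Big)\frac pq\right].
\end{equation}
There are a Carnot group of step $2N-1$ and an $\alpha$-H\"older function $0\le a\le1$ such that the integral with
\begin{equation}\label{bad}
F(x,z)=|z|^p+|(z_1,\dots,z_{m-1})|^q+a(x)|z|^q
\end{equation}
has a bounded minimizer with no continuous representative. This integrand satisfies \eqref{A}, \eqref{U} and \eqref{E}.
\end{theorem}

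\begin{remark}[Sharpness]
The bracket in \eqref{gap3} is less than $1$. For instance, $\alpha=1$, $p=15.02$, $q=16$, $N=2$ are admissible. In step one, \eqref{gap2} reads $q<p+\alpha$, so the singularity is due to non-commutativity. Letting $N\to\infty$, we see that no $\theta>0$ allows \eqref{gap} to be replaced by $q-p<\alpha[\theta+(1-\theta)p/q]$. It is in this sense that \eqref{gap} is optimal. The exponents in Theorem \ref{t3} grow with $N$. We do not determine the exact threshold for a fixed $p$ or a fixed non-commutative group, and we do not claim that \eqref{gap2} is optimal for $k\ge2$.
\end{remark}

\section{Preliminary facts}

For background we refer to \cite{BLU}. We write $\|g\|=d(0,g)$, $B_r=B_r(0)$, and $\delta_r$ for the dilations. Set $\G_j:=\exp(V_j\oplus\dots\oplus V_k)$, with $\G_{k+1}$ trivial. We use the following standard facts.
\begin{itemize}
\item If $g\in\G_j$ and $y\in\G$, then $g^{-1}y^{-1}gy\in\G_{j+1}$.
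\item If $g\in\exp V_j$, then $\|g^2\|=2^{1/j}\|g\|$.
\item Each $g\in\G_j$ is a product $g'g''$ with $g'\in\exp V_j$, $g''\in\G_{j+1}$ and $\|g'\|+\|g''\|\le c\|g\|$.
\item If $|Xv|\le1$ in $B_2$, then $v$ is $1$-Lipschitz in $B_1$.
\end{itemize}
Haar measure is bi-invariant, so integration along a geodesic gives
\begin{equation}\label{transl}
\int_\G|\psi(xg)-\psi(x)|\,dx\le\|g\|\int_\G|X\psi|\,dx,\qquad\psi\in W^{1,1}(\G).
\end{equation}
Finally, put $p_0:=\min\{p,2\}$ and $J(z):=(1+|z|^2)^{p_0/2}-1\le|z|^{p_0}$.

\begin{lemma}\label{stable}
Condition \eqref{U} is preserved by sums, nonnegative multiples, averages, linear changes of $z$ and infimal convolution. It holds for $J$ and for $|z|^r$, $r>1$, with every $s\ge2$ and a suitable $L$.
\end{lemma}
\begin{proof}
Doubling is clearly preserved. The second inequality reads $F(z-z')\le(L\D F)^{1/s}[F(z)+F(z')]^{1-1/s}$, and H\"older's inequality lets us add or average such bounds. Let $F(z)=\min_y\{F_1(y)+F_2(z-y)\}$, and let $y,y'$ be optimal for $z,z'$. Then
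\begin{equation}\label{infc}
\D F(z,z')\ge\D F_1(y,y')+\D F_2(z-y,z'-y').
\end{equation}
Also $F(z-z')\le F_1(y-y')+F_2((z-y)-(z'-y'))$, so H\"older's inequality applies again.

For the examples let $R=|z|+|z'|$, and let $h$ be $(1+R)^{p_0-2}$ or $R^{r-2}$, respectively. Then $\D F\gtrsim h|z-z'|^2$, $F(z)+F(z')\gtrsim hR^2$ and $F(z-z')\lesssim hR|z-z'|$. This gives $s=2$. Larger $s$ follow because $F(z-z')\lesssim F(z)+F(z')$.
\end{proof}

\section{Midpoint inequalities}\label{mid}

In this section $K\ge1$, $s\ge2$, and $f\colon B_2\times\R^m\to[0,\infty)$ is convex in $z$, with
\begin{equation}\label{norm}
\begin{cases}
f(x,z)\le K,\quad|f(x,z)-f(x',z)|\le Kd(x,x')^\alpha&\text{for }|z|\le3,\\
\D f(x;z,z')\ge|z-z'|^s&\text{for }|z|,|z'|\le1.
\end{cases}
\end{equation}
By convexity $f(x,\cdot)$ is $K$-Lipschitz on $\{|z|\le2\}$. The function $v$ satisfies $|Xv|\le1$ in $B_2$ and minimizes $\int f(x,Xv)\,dx$ under compactly supported Lipschitz perturbations. We write $D_g(x):=v(xg)-v(x)$.

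\subsection{One scale}
\begin{lemma}\label{one}
Let $r:=\|g\|>0$, $\rho\ge16r$ and $B_{2\rho}(x_0)\subset B_1$. Define
\begin{gather*}
\vartheta:=\sup_{y\in B_\rho}\|y^{-1}gy\|,\qquad e_0:=\sup_{y\in B_\rho}|v(x_0gy)-v(x_0yg)|,\\
\eps:=[K(\vartheta^\alpha+r/\rho)]^{1/s},\qquad e:=12(3Q+2)\,r\eps\log(\rho/r).
\end{gather*}
Then there is $x_1\in B_\rho(x_0)$ with
\[
D_g(x_0)\le\tfrac12D_{g^2}(x_1)+2(e_0+e).
\]
\end{lemma}
\begin{proof}
If $e_0+e\ge r$, take $x_1=x_0$. So assume $e_0+e<r$, and translate $x_0$ to the origin. Put
\[
v_1(y):=v(gy),\qquad w:=v_1-v,\qquad\varphi(y):=8r\|y\|/\rho,\qquad W:=w-\varphi .
\]
Then $|w-D_g|\le e_0$ on $B_\rho$, and $W(0)=D_g(0)$. For $t\ge t_0:=W(0)-e$ let $E_t:=\{y\in B_\rho:W(y)>t\}$. Since $w-t_0\le3r$, we have $E_t\subset B_{3\rho/8}$. We extend $\psi:=(W-t)_+$ by zero outside $B_\rho$.

By left invariance, $v_1$ is a minimizer for the integrand $f(gy,\cdot)$. Compare $v$ with $v+\psi/2$, and $v_1$ with $v_1-\psi/2$. On $E_t$ the competitors have gradients $\frac12(Xv+Xv_1)\mp\frac12X\varphi$. Add the two inequalities and use \eqref{norm} together with $d(gy,y)\le\vartheta$. This gives
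\[
\int_{E_t}|Xw|^s\,dy\le\int_{E_t}\D f(y;Xv,Xv_1)\,dy\le K\Big(2\vartheta^\alpha+\frac{8r}\rho\Big)|E_t|.
\]
As $\eps\ge r/\rho$, it follows that $\int|X\psi|\,dy\le12\eps|E_t|$.

We claim that some $y$ has both $y$ and $yg$ in $E_{t_0}$. If not, then $\psi(y)\psi(yg)\equiv0$ for every $t\ge t_0$. By \eqref{transl}, the function $\Phi(t):=\int(W-t)_+\,dy$ satisfies
\[
2\Phi(t)=\int|\psi(yg)-\psi(y)|\,dy\le12r\eps|E_t|=-12r\eps\,\Phi'(t)\quad\text{for a.e. }t\ge t_0.
\]
Hence
\[
\Phi(t_0+e/2)\le\Phi(t_0)\exp\Big(-\frac e{12r\eps}\Big)\le3r|B_\rho|(r/\rho)^{3Q+2}.
\]
On the other hand $W$ is $3$-Lipschitz, so $\Phi(t_0+e/2)\ge(e/4)|B_{e/12}|$. Since $e\ge r^2/\rho$, the two bounds give $1\le(12r/\rho)^{Q+1}$, which is false.

For the point $y$ just found, $w(y)$ and $w(yg)$ both exceed $D_g(0)-e$. Therefore
\[
D_{g^2}(y)=D_g(y)+D_g(yg)\ge2D_g(0)-2e-2e_0 .\qedhere
\]
\end{proof}

\subsection{Descent through the layers}
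\begin{proposition}\label{key}
Let $0<\beta<\alpha/(s+2)^{k-1}$. There are $c,r_0>0$, depending on $\G,s,\alpha,\beta$, such that
\begin{equation}\label{vert}
|v(x)-v(x')|\le cK^{1/s}d(x,x')^{1+\beta/s}\quad\text{if }x,x'\in B_{1/2},\ x^{-1}x'\in\G_2,
\end{equation}
and
\begin{equation}\label{hor}
\|Xv\|_{L^\infty(B_{1/4})}\le\frac1r\osc_{B_1}v+c\,(Kr^\beta)^{1/s}\quad\text{if }0<r\le r_0.
\end{equation}
\end{proposition}
\begin{proof}
Set $\beta_j:=(s+2)^{j-1}\beta$ and $t_j:=\frac12+\frac{j-2}{4k}$. For $2\le j\le k+1$ consider the statement
\[
(P_j)\qquad|v(x)-v(x')|\le cK^{1/s}d(x,x')^{1+\beta_j/s}\quad\text{if }x,x'\in B_{t_j},\ x^{-1}x'\in\G_j .
\]
The statement $(P_{k+1})$ is trivial. Let $1\le j\le k$ and assume $(P_{j+1})$. Take $g\in\exp V_j$ with $r=\|g\|\le r_0$, and $x_0\in B_{t_j+1/(8k)}$. We apply Lemma \ref{one} with $\rho=r^{1-\eta}$, where $\eta\in(\beta_j,1)$ is chosen as follows. We take $r_0$ so small that $\rho\ge16r$ and $B_{2\rho}(x_0)\subset B_{t_{j+1}}$.

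If $j=k$, then $g$ is central, so $e_0=0$ and $\vartheta=r$. We pick any $\eta\in(\beta_k,\alpha)$.

If $j<k$, we pick $\eta=\beta_{j+1}/(s+1+\beta_{j+1})$. Then $\beta_j<\eta\le\alpha(1-\eta)$, so $\vartheta^\alpha\le(3\rho)^\alpha\le3r^\eta$. By $(P_{j+1})$,
\[
e_0\le cK^{1/s}\rho^{1+\beta_{j+1}/s}=cK^{1/s}r^{1+\eta/s}.
\]
In both cases the inequality $\eta>\beta_j$ absorbs the logarithm, and we obtain
\[
D_g(x_0)\le\tfrac12D_{g^2}(x_1)+cK^{1/s}r^{1+\beta_j/s},\qquad d(x_0,x_1)\le r^{1-\eta}.
\]
Start from $x_0\in B_{t_j}$ and iterate this along $g_i:=g^{2^i}$, for which $\|g_i\|=2^{i/j}\|g\|$. The base points move by at most $cr_0^{1-\eta}\le1/(8k)$ in total. So, as long as $\|g_{I-1}\|\le r_0$,
\begin{equation}\label{iter}
D_g(x_0)\le2^{-I}D_{g_I}(x_I)+cK^{1/s}\sum_{i<I}2^{-i}\|g_i\|^{1+\beta_j/s}.
\end{equation}

Suppose $j\ge2$, and let $I$ be the first index with $\|g_I\|>r_0$. The first term in \eqref{iter} is at most $2\|g\|^2/r_0$. The sum is at most $c\|g\|^{1+\beta_j/s}$, because $1+\beta_j/s<3/2<j$. For a small $g\in\G_j$, write $g=g'g''$, and use this bound for $g'$ and $(P_{j+1})$ for $g''$. For the remaining $g$, the Lipschitz bound is enough. This proves $(P_j)$, and $(P_2)$ implies \eqref{vert}.

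Suppose $j=1$, and take $g=\exp(2^{-I}r\xi)$ with $\xi\in V_1$, $|\xi|=1$ and $r\le r_0$. Dividing \eqref{iter} by $2^{-I}r$ gives
\[
\frac{D_g(x_0)}{\|g\|}\le\frac1r\osc_{B_1}v+cK^{1/s}r^{\beta/s}.
\]
Letting $I\to\infty$ yields \eqref{hor}.
\end{proof}

\section{Theorems \ref{t1} and \ref{t2}}

We fix $B_{2R}\Subset\Omega$, centred at the origin, with $R\le1$. We first regularize $F$, then prove an a priori estimate and pass to the limit. H\"older continuity of the gradient comes last.

\subsection{Regularized integrands}
For $n\ge1$ and $\sigma\in(0,1]$ define
\begin{align*}
F_n(x,z)&:=\min_{y\in\R^m}\{F(x,y)+nJ(z-y)\}\le F(x,z),\\
G(x,z)&:=\int_\G F_n(gx,z)\phi(g)\,dg+\sigma|z|^2,\qquad x\in B_R.
\end{align*}
Here $\phi$ is a mollifier such that $d(gx,x)\le R/n$ for $g\in\operatorname{supp}\phi$ and $x\in B_R$. Let $\omega(t):=\min\{t^p,nt^{p_0}\}$.

\begin{lemma}\label{reg}
With constants independent of $n,\sigma,\phi$,
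\begin{gather}
c^{-1}\omega(|z|)-c\le G(x,z)-\sigma|z|^2\le c\min\{1+|z|^q,\,n|z|^{p_0}\},\label{G1}\\
|G(x,z)-G(x',z)|\le c\,d(x,x')^\alpha(1+\omega(|z|))^{q/p}.\label{G2}
\end{gather}
If $F$ satisfies \eqref{U}, so does $G$. If $F$ satisfies \eqref{E}, then for $M\ge1$ and $|z|,|z'|\le M$,
\begin{equation}\label{G3}
\D G(x;z,z')\ge c^{-1}(\omega(M)+\sigma M^2)\big(|z-z'|/M\big)^{\max\{p,2\}}.
\end{equation}
\end{lemma}
\begin{proof}
Left translations are isometries, so it is enough to consider $F_n$. Let $y$ be optimal for $(x,z)$. The choices $y=z$ and $y=0$ give the upper bound in \eqref{G1}. The lower bound holds because $|y|$ or $|z-y|$ is at least $|z|/2$.

Comparison with $y=0$ also gives $|z-y|\le|z|$ and $F(x,y)\le n|z|^{p_0}$. Hence $|y|^p\le c(1+\omega(|z|))$. Using $y$ as a competitor at $x'$ proves \eqref{G2}.

Condition \eqref{U} follows from Lemma \ref{stable}. For \eqref{G3}, let $s=\max\{p,2\}$. On $\{|z|\le2M\}$ we have $\D F\gtrsim M^p(|z-z'|/M)^s$ and $\D J\gtrsim M^{p_0}(|z-z'|/M)^s$. Now use \eqref{infc}.
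\end{proof}

The next qualitative fact is a version of Capogna's theorem \cite{Ca}. We include a proof.

\begin{lemma}\label{qual}
Every minimizer $u\in W^{1,2}(B_R)$ for $G$ is locally Lipschitz.
\end{lemma}
\begin{proof}
Here constants may depend on $n,\sigma,\phi,u$, and all estimates are interior ones. The field $A=\partial_zG$ is Lipschitz and strongly monotone in $z$, and $A(x,0)=0$. Moreover $|A(x,z)-A(x',z)|\le C|x-x'||z|$ in exponential coordinates.

Thus $u$ solves a linear equation $\operatorname{div}_X(bXu)=0$ with $b$ measurable and uniformly elliptic. By De Giorgi--Nash--Moser theory \cite{CDG}, solutions of such equations are H\"older continuous, with the corresponding decay of energy. Fix an irrational $\theta>0$ below their H\"older exponent. Then $u\in C^{0,\theta}$ and $\int_{B_\rho(x)}|Xu|^2\le C\rho^{Q-2+2\theta}$.

For $\xi$ in the Lie algebra, $w_h(x):=u(\exp(h\xi)x)-u(x)$ solves
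\[
\operatorname{div}_X(b_hXw_h)=\operatorname{div}_Xf_h,\qquad|f_h(x)|\le C|h|\,|Xu(\exp(h\xi)x)|,
\]
with the same ellipticity bounds. Comparison with the homogeneous equation and Campanato's iteration give $[w_h]_{C^{0,\theta}}\le C(\|w_h\|_\infty+|h|)$.

We have $d(\exp(h\xi)x,x)\le C|h|^{1/k}$. So a bound $\|w_h\|_\infty\le C|h|^a$ with $a<1$ implies $\|w_{2h}-2w_h\|_\infty\le C|h|^{a+\theta/k}$. Summing dyadically gives $\|w_h\|_\infty\le C|h|^{\min\{1,a+\theta/k\}}$. Starting from $a=\theta/k$, we reach $a=1$ in finitely many steps. Hence $u$ is locally Lipschitz in the Euclidean sense.
\end{proof}

\subsection{A priori $L^\infty$-bounds}
\begin{proposition}\label{apriori}
Assume the hypotheses on $F,p,q$ of Theorem \ref{t1} or of Theorem \ref{t2}. Let $u\in W^{1,2}(B_R)$ be a bounded minimizer for $G$. Then, for every ball $B\subset B_R$ of radius $t$,
\[
\|Xu\|_{L^\infty(B/2)}\le c\big((1+\|u\|_\infty)/t\big)^\chi ,
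\]
with $c,\chi$ independent of $n,\sigma,\phi$.
\end{proposition}

We may take $B=B_R$. Below, ``large'' means at least $c((1+\|u\|_\infty)/R)^c$ for a suitable $c$.

\begin{proof}[Proof in the setting of Theorem \ref{t1}]
\emph{Step 1: lifting.} Let $\pi$ be the canonical homomorphism onto $\G$ from the free Carnot group of rank $m$ and step $k$. It is $1$-Lipschitz, maps balls onto balls of the same radius, and satisfies $X(u\circ\pi)=(Xu)\circ\pi$. Integrating test functions over the cosets of $\ker\pi$ shows that $u\circ\pi$ solves the Euler--Lagrange equation of $G(\pi x,z)$. By convexity it is minimal under Lipschitz perturbations.

We may therefore assume that $\G$ is free. Then every invertible linear map of $V_1$ extends to an automorphism of $\G$.

\emph{Step 2: halving the energy density.} By \eqref{gap},
\[
\eps:=\min\Big\{\frac1q-\frac{q-p}{\alpha p},\ \frac1{2q+4}\Big\}>0.
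\]
We claim that if $\lambda$ is large and $G(x,Xu)\le\lambda$ a.e.\ in $B_{\lambda^{-\eps}}(x_0)\subset B_R$, then $G(x,Xu)\le\lambda/2$ a.e.\ near $x_0$. Set
\[
1/\varrho:=\min\{\lambda^{1/q},(\lambda/\sigma)^{1/2}\},\qquad\ell:=\lambda^\eps\varrho\le\lambda^{-\eps}.
\]
Suppose that $G(x_1,z)\le\Lambda\lambda$ for some $x_1\in B_\ell(x_0)$. Then
\begin{equation}\label{frozen}
|G(x,z)-G(x',z)|\le c(\Lambda)\,\lambda\,\big(d(x,x')/\ell\big)^\alpha\qquad\text{for }x,x'\in B_\ell(x_0).
\end{equation}
Indeed, if $\varrho=\lambda^{-1/q}$, then \eqref{G1} gives $1+\omega(|z|)\le c\lambda$, and $\ell^\alpha\lambda^{q/p}\le\lambda$ by the choice of $\eps$. Otherwise \eqref{G1} gives $|z|\le c(\lambda/\sigma)^{1/2}\le c\lambda^{1/q}$, so $(1+\omega(|z|))^{q/p}\le c\lambda$. In both cases \eqref{G2} applies.

Consider the symmetric convex body $\mathcal K:=\{z:G(x_0,\pm z)\le c_1\lambda\}$. By \eqref{G1}, \eqref{frozen} and doubling, we can fix $c_1$ so that $\mathcal K$ contains the ball $\{|z|\le1/\varrho\}$ and all the sets $\{G(x,\cdot)\le\lambda\}$ with $x\in B_\ell(x_0)$. John's theorem provides a matrix $T$ with
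\[
\mathcal K\subset T\{|z|\le1\}\subset\sqrt m\,\mathcal K .
\]
In particular $\|T^{-1}\|\le\varrho$. Let $\Psi$ be the automorphism that acts on $V_1$ as $\frac12\lambda^\eps(T^{-1})^{t}$. It is $(\ell/2)$-Lipschitz, so $x_0\Psi(B_2)\subset B_\ell(x_0)$. On $B_2$ define
\[
v(x):=2\lambda^{-\eps}u(x_0\Psi(x)),\qquad f(x,z):=\lambda^{-1}G(x_0\Psi(x),Tz).
\]
Then $Xv(x)=T^{-1}Xu(x_0\Psi(x))$. Hence $|Xv|\le1$, and $v$ is a minimizer for $f$.

By doubling and \eqref{frozen}, the first line of \eqref{norm} holds with $K=c$. Also $f(x,z)>1$ when $|z|=2$. Doubling then gives $f(x,z)\ge c^{-1}|z|^a$ for $|z|\le2$, where $a\ge1$ depends only on the doubling constant. So \eqref{U} yields $\D f\ge c^{-1}|z-z'|^{as}$ for $|z|,|z'|\le1$.

Thus a fixed multiple of $f$ satisfies \eqref{norm}, with $as$ in place of $s$ and with $K$ independent of $\lambda$. We use \eqref{hor} with $r=\lambda^{-\eps/2}$ and find $\eps'>0$ such that
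\[
|Xv|\le c(1+\|u\|_\infty)\lambda^{-\eps'}\qquad\text{in }B_{1/4}.
\]
By convexity $f(x,Xv)\le c|Xv|$. This is at most $1/2$ for large $\lambda$, and the claim follows.

\emph{Step 3: iteration.} Fix a large $\lambda_0$ with $\sum_{i\ge0}(2^i\lambda_0)^{-\eps}\le R/4$. By Lemma \ref{qual}, $G(x,Xu)\le2^I\lambda_0$ in $B_{3R/4}$ for some $I$. We apply the claim with $\lambda=2^I\lambda_0,\dots,2\lambda_0$, reducing the radius by $\lambda^{-\eps}$ each time. This gives $G(x,Xu)\le\lambda_0$ in $B_{R/2}$, and \eqref{G1} concludes the proof.
\end{proof}

\begin{proof}[Proof in the setting of Theorem \ref{t2}]
Let $s=\max\{p,2\}$. Choose $\beta<\alpha/(s+2)^{k-1}$ and $\eps>0$ with $q-p<\beta(1-3\eps)$. Suppose that $M$ is large and $|Xu|\le M$ in $B_{2M^{-\eps}}(x_0)\subset B_R$. Define
\[
v(x):=M^{\eps-1}u(x_0\delta_{M^{-\eps}}x),\qquad f(x,z):=\frac{c\,G(x_0\delta_{M^{-\eps}}x,Mz)}{\omega(M)+\sigma M^2}.
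\]
Both $\min\{M^q,nM^{p_0}\}$ and $\omega(M)^{q/p}$ are at most $M^{q-p}\omega(M)$. So Lemma \ref{reg} gives \eqref{norm} with $K=cM^{q-p}$. From \eqref{hor} with $r=M^{2\eps-1}$ we get
\[
|Xv|\le2\|u\|_\infty M^{-\eps}+cM^{-\beta\eps/s}\le1/2\qquad\text{in }B_{1/4}.
\]
Hence $|Xu|\le M/2$ near $x_0$, and we iterate as in Step 3.
\end{proof}

\subsection{Approximation and proof of \eqref{est}}
Let $u$ be as in Theorem \ref{t1} or \ref{t2}, and fix $n$. Since $F_n\le\min\{F,n|z|^{p_0}\}$, we can make three choices in turn. We take $\phi$ sufficiently concentrated, then a mollification $\tilde u_n$ of $u$, and then $\sigma\le1/n$. The resulting integrand $G_n$ can be made to satisfy
\[
\int_{B_R}G_n(x,X\tilde u_n)\,dx\le\F(u,B_R)+\frac1n,\qquad\|\tilde u_n-u\|_{W^{1,p}(B_R)}\le\frac1n .
\]
Let $u_n$ be the minimizer for $G_n$ in $\tilde u_n+W^{1,2}_0(B_R)$. By truncation, $|u_n|\le\|u\|_{L^\infty(B_{2R})}$. By \eqref{G1}, a subsequence converges weakly in $W^{1,p_0}(B_R)$ to some $w\in u+W^{1,p_0}_0(B_R)$. By Proposition \ref{apriori}, the gradients $Xu_n$ are locally uniformly bounded, and $w$ satisfies \eqref{est}.

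Next, $G_n\to F$ uniformly on $B_R\times\{|z|\le M\}$ for every $M$, because the optimal $y$ in the definition of $F_n$ tends to $z$ uniformly. By lower semicontinuity, for $t<R$,
\[
\F(w,B_t)\le\liminf_n\int_{B_t}G_n(x,Xu_n)\,dx\le\F(u,B_R).
\]
So $\F(w,B_R)\le\F(u,B_R)$. Each of \eqref{U} and \eqref{E} makes $F(x,\cdot)$ strictly convex. Hence $w=u$, and \eqref{est} follows.

\subsection{Gradient H\"older continuity}
Assume \eqref{E}. We work in a ball where $|Xu|\le M$, with $M\ge1$, and we let constants depend on $M$ and on the ball. After rescaling, \eqref{vert} applies to $u$. So there is $\gamma>0$ such that, locally,
\begin{equation}\label{flat}
|u(x)-u(x')|\le Cd(x,x')^{1+\gamma}\qquad\text{if }x^{-1}x'\in\G_2 .
\end{equation}
We now compare $u$ with solutions of a Euclidean problem.

Let $A=\partial_zF$. By \eqref{E}, $A(x,\cdot)$ is locally H\"older continuous, uniformly in $x$. Interpolating with \eqref{A} gives $|A(x,z)-A(x',z)|\le Cd(x,x')^{\alpha'}$ for $|z|\le M$ and some $\alpha'>0$.

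Fix a point and translate it to the origin. Let $\tilde F(z):=\zeta_0(z)F(0,z)+\Lambda h(|z|)$, where $\zeta_0$ is a cutoff between the radii $2M$ and $3M$. Here $h$ is convex and $C^2$, vanishes on $[0,M]$, and has $h''(t)=t^{p-2}$ for $t\ge3M/2$. For large $\Lambda$ we have $\partial_{zz}\tilde F\approx H^{(p-2)/2}\,\mathrm{Id}$, and $\tilde F=F(0,\cdot)$ on $\{|z|\le M\}$. Put $\tilde A=\partial_z\tilde F$.

We use exponential coordinates $(y,t)$, with $y\in V_1$ and $t=(t_2,\dots,t_k)$. For small $r$ set
\[
\eta:=\frac\gamma{2+\gamma},\quad\rho:=r^{1-\eta},\quad U_r:=\{|y|<r\},\quad\Sigma:=U_r\times\{|t_j|<\rho^j,\ 2\le j\le k\}.
\]
By \eqref{flat}, $|u(y,0)-u(y',0)|\le M|y-y'|+Cr^{1+\gamma}$ on $U_r$. So $\bar u(y):=\inf_{y'\in U_r}\{u(y',0)+M|y-y'|\}$ is $M$-Lipschitz, and
\[
|u-\bar u|\le e:=C\rho^{1+\gamma}=Cr^{1+\eta}\qquad\text{on }\Sigma .
\]
Let $v$ minimize $\int_{U_r}\tilde F(Dv)\,dy$ with boundary values $\bar u$. Then $|v-\bar u|\le Cr$ and $\mint_{U_r}|Dv|^p\le C$. The Euclidean theory \cite{To,Man} gives $\beta_0>0$ with
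\begin{equation}\label{eucl}
\|Dv\|_{L^\infty(U_{r/2})}+r^{\beta_0}[Dv]_{C^{0,\beta_0}(U_{r/2})}\le C .
\end{equation}
As a function on $\Sigma$, $v$ has $Xv=Dv$ and solves $\operatorname{div}_X\tilde A(Xv)=0$.

Take a cutoff $\zeta(t)$ adapted to $\Sigma$, so that $|X\zeta|\le C/\rho$. Let $\psi:=(u-v-e)_+$. Since $\psi\le(\bar u-v)_+$, we have $\zeta\psi\in W^{1,p}_0(\Sigma)$. Testing the equations of $u$ and $v$ with $\zeta\psi$ gives
\[
\mint_\Sigma\zeta\,\mathbf 1_{\{\psi>0\}}\big(\tilde A(Xu)-\tilde A(Dv)\big)\cdot(Xu-Dv)\,dx\le C\Big(\rho^{\alpha'}+\frac r\rho\Big).
\]
Monotonicity and H\"older's inequality yield $\mint_\Sigma|X(\zeta\psi)|\le Cr^{\eta_1}$ for some $\eta_1\in(0,\eta]$.

Right translation by $\exp(2rX_1)$ moves $\Sigma$ off itself, so \eqref{transl} gives $\mint_\Sigma\zeta\psi\le Cr^{1+\eta_1}$. Now $(\bar u-v)_+\le\psi+2e$, and the same argument applies to $v-u$. Hence $\mint_{U_r}|\bar u-v|\le Cr^{1+\eta_1}$. Both functions are Lipschitz on $U_{r/2}$, so
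\[
|\bar u-v|\le Cr^{1+\eta_2}\quad\text{on }U_{r/4},\qquad\eta_2:=\frac{\eta_1}{m+1}.
\]
Let $\tau:=r^{1+\eta_2/2}$. By \eqref{eucl}, on $B_\tau$ we have
\[
|u-v(0)-Dv(0)\cdot y|\le C\big(r^{1+\eta_2}+\tau(\tau/r)^{\beta_0}\big)\le C\tau^{1+\beta_1}
\]
for some $\beta_1>0$. This holds around every point and for all small $\tau$. Comparing the affine functions at neighbouring scales and points shows that their slopes converge at the rate $\tau^{\beta_1}$ to a $C^{0,\beta_1}$ function, which is $Xu$. Theorems \ref{t1} and \ref{t2} are proved. \qed

\section{Theorem \ref{t3}}

\subsection{Parameters and the group}
Let $D:=2N-2$ and $n:=D+1$. Condition \eqref{gap3} says that
\begin{equation}\label{gam}
q(\gamma-1)>\frac\alpha N(\gamma+N-1)
\end{equation}
holds for $\gamma=q/p$. It also holds for $\gamma=2$. So we can fix $1<\gamma<\min\{2,q/p\}$ satisfying \eqref{gam}. Since $q\ge4N^2$, the number $\kappa:=q-2-n(D+\gamma)$ is positive.

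Put $V(b):=n+(2+\kappa)b$ and $b_0:=1/(D+\gamma)$. Then $V(b_0)=qb_0$ and $1-Db_0=\gamma b_0$. For $b'<b_0<b$ close to $b_0$ we therefore have $1-Db>b$ and
\begin{gather}
qb'<V(b'),\qquad p(1-Db')<V(b'),\label{c1}\\
qb>V(b),\qquad q(1-Db)-\frac\alpha N\big(1-Db+(N-1)b\big)>V(b).\label{c2}
\end{gather}

Fix an integer $l>\kappa$ and a self-similar Cantor set $\mathcal C\subset[0,1]^l$ of dimension $l-\kappa$. Its natural probability measure $\mathfrak m$ gives mass at most $C\rho^{l-\kappa}$ to balls of radius $\rho$. For $y=(y',y'')\in\R^2\times\R^l$ let $\Delta(y):=\dist(y,\{0\}\times\mathcal C)$. Then $|\{\Delta<\rho\}|\le C\rho^{2+\kappa}$ for $\rho\le2$.

The group $\G$ has coordinates $y$ and $t_\beta$, where $\beta\in\mathbb N_0^2$ and $|\beta|\le D$. Its law is
\[
(y,t_\beta)\cdot(\tilde y,\tilde t_\beta)=\Big(y+\tilde y,\ t_\beta+\sum_{\nu\le\beta}\tbinom\beta\nu(y')^{\beta-\nu}\,\tilde t_\nu\Big).
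\]
It is a Carnot group of step $D+1$, with horizontal gradient $X=(Z,Y)$, where
\[
Z=\nabla_y,\qquad Y=\sum_{|\beta|\le D}(y')^\beta\partial_{t_\beta}.
\]
Let $t=(t_0,\dots,t_D)\in\R^n$ collect the coordinates with $|\beta|=D$, and let $t'$ denote the other $t_\beta$. On functions of $(y,t)$ alone,
\[
Y=P(y')\cdot\nabla_t,\qquad P_i(y')=y_1^{D-i}y_2^i .
\]
The fields $Z,Y$ satisfy H\"ormander's condition in the variables $(y,t)$.

\subsection{The coefficient and the minimizer}
Let $e_0,\dots,e_D$ be the standard basis of $\R^n$, and set
\[
W_+:=\operatorname{span}\{e_0,\dots,e_{N-2}\},\qquad e_*:=e_{N-1},\qquad W_-:=\operatorname{span}\{e_N,\dots,e_D\}.
\]
The closed cones $W_\pm\pm[0,\infty)e_*$ meet only at $0$. So there is a smooth $0$-homogeneous function $U\colon\R^n\setminus\{0\}\to[-1,1]$ that equals $\pm1$ on open cones $\Gamma_\pm$ containing them, the origin excepted.

Let $\zeta$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
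\begin{gather*}
u_0(y,t):=U(t)\,\zeta\big(\Delta(y)/|t|^{b'}\big),\qquad\mathcal O_\pm:=\{t\in\Gamma_\pm,\ \Delta(y)<|t|^{b'}\}\subset\G,\\
a(x):=\min\big\{1,\ d\big(x,\G\setminus(\mathcal O_+\cup\mathcal O_-)\big)\big\}^\alpha .
\end{gather*}
The function $a$ is $\alpha$-H\"older. It is independent of $t'$, because translations in $t'$ are isometries. Moreover $a\,Xu_0=0$. The integrand \eqref{bad} satisfies \eqref{A}, \eqref{E} with $\mu=0$, and \eqref{U} by Lemma \ref{stable}.

Let $\F_0$ be the integral of \eqref{bad} in the variables $(y,t)$. On $\{|t|\approx\tau\}$, the support of $u_0$ has measure at most $C\tau^{V(b')}$. There $|Zu_0|\le C\tau^{-b'}$ and $|Yu_0|\le C\tau^{Db'-1}$. The set $\{t=0\}$ has codimension $n\ge3$, so these are the distributional derivatives of $u_0$. By \eqref{c1}, there is $\eps>0$ with
\begin{equation}\label{small}
\F_0(u_0,\{|t|<\tau\})\le C\tau^\eps\qquad\text{for }\tau\le1.
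\end{equation}
For a small $\tau_*>0$ let $\Omega_0:=\{\Delta<3,\ |t|<\tau_*\}$. The direct method and truncation give a function $u$, with $|u|\le1$, that minimizes $\F_0(\cdot,\Omega_0)$ among functions with locally integrable horizontal gradient that equal $u_0$ outside $\Omega_0$.

This $u$ is a minimizer on $\{(y,t)\in\Omega_0\}\subset\G$. Indeed, take a compactly supported perturbation and average it in $t'$ over a large cube. Averaging commutes with $X$, and by Jensen's inequality it does not increase the energy. The averaged function is a competitor for $\F_0$.

\subsection{A lower bound for the coefficient}
For $\tau>0$ and $c\in\mathcal C$ set
\begin{gather*}
\rho:=\tau^b,\qquad r:=\tau/\rho^D\le\rho,\qquad\ell:=\delta\,(r\rho^{N-1})^{1/N}\le\delta\rho,\\
\Psi_{\tau,c}(y,t):=\big((0,c)+\rho y,\ \tau t\big).
\end{gather*}
Let $\Sigma^+$ and $\Sigma^-$ be the Euclidean balls of radius $\delta$ centred at $(y',y'',t)=((1,0),0,e_*)$ and $((0,1),0,-e_*)$. We claim that, if $\delta$ and then $\tau$ are small,
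\begin{equation}\label{lower}
\Psi_{\tau,c}(\Sigma^\pm)\subset\mathcal O_\pm\qquad\text{and}\qquad a\ge\ell^\alpha\ \text{ on }\Psi_{\tau,c}(\Sigma^\pm).
\end{equation}
By symmetry we consider the plus sign. Take a horizontal curve of length at most $\ell$ starting at a point $(\bar y,\bar t)$ of that set. Along it $|y-\bar y|\le\ell$.

Write $P(y')=y_1^D\,\mathbf c(y_2/y_1)$ with $\mathbf c(s)=(1,s,\dots,s^D)$. All derivatives of $P$ at $\bar y'$ of order at most $N-2$ lie in
\[
W:=\operatorname{span}\{\mathbf c^{(i)}(\bar y_2/\bar y_1):\ 0\le i\le N-2\}.
\]
This subspace makes an angle $O(\delta)$ with $W_+$. By Taylor's formula, along the curve $P(y')$ stays within $C\ell^{N-1}\rho^{D-N+1}$ of $W$. The $t$-coordinate of the endpoint is therefore within $C\ell^N\rho^{D-N+1}=C\delta^N\tau$ of $\bar t+W$. So, for some $w\in W_+$,
\[
t/\tau=e_*+w+O\big(\delta(1+|w|)\big).
\]
For small $\delta$ this forces $t\in\Gamma_+$ and $|t|\ge\tau/2$. Since $b'<b$, we also have $\Delta(y)\le3\rho<(\tau/2)^{b'}$ for small $\tau$. Thus the endpoint lies in $\mathcal O_+$, and \eqref{lower} follows.

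\subsection{Discontinuity}
Let $\tau_i:=2\tau_*\theta^i$. We fix $\theta<1$ so close to $1$ that
\[
\Psi_{\tau_{i+1},c}\big(\tfrac14\Sigma^\pm\big)\subset\Psi_{\tau_i,c}\big(\tfrac12\Sigma^\pm\big).
\]
Let $m_i^\pm(c)$ be the mean of $u$ over $\Psi_{\tau_i,c}(\frac14\Sigma^\pm)$. For $i=0$ these sets lie outside $\Omega_0$ and inside $\mathcal O_\pm$. Hence $m_0^\pm(c)=\pm1$.

Jerison's Poincar\'e inequality \cite{Je} and a chain of balls give
\[
\|w-(w)_{\Sigma^\pm/2}\|_{L^q(\Sigma^\pm/2)}\le C\|Xw\|_{L^q(\Sigma^\pm)}.
\]
The map $\Psi_{\tau,c}$ rescales $Z$ by $\rho$ and $Y$ by $r$. Using \eqref{lower}, with $\rho_i,r_i,\ell_i$ corresponding to $\tau_i$, we get
\[
|m_i^\pm(c)-m_{i+1}^\pm(c)|\le C\big(\rho_i+r_i\ell_i^{-\alpha/q}\big)\Big(\mint_{\Psi_{\tau_i,c}(\Sigma^\pm)}F(x,Xu)\,dy\,dt\Big)^{1/q}.
\]
The set $\Psi_{\tau_i,c}(\Sigma^\pm)$ has measure comparable to $\rho_i^{2+l}\tau_i^n$. A given point belongs to it only for $c$ in a set of $\mathfrak m$-measure at most $C\rho_i^{l-\kappa}$. By minimality and \eqref{small}, $\F_0(u,\{|t|<4\tau_*\})\le C\tau_*^\eps$. Integrating in $c$ therefore gives
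\[
\int_{\mathcal C}|m_i^\pm-m_{i+1}^\pm|\,d\mathfrak m\le C\tau_*^{\eps/q}\Big(\frac{\rho_i^q+r_i^q\ell_i^{-\alpha}}{\tau_i^{V(b)}}\Big)^{1/q}\le C\tau_*^{\eps/q}\tau_i^{\eps'},
\]
where $\eps'>0$ by \eqref{c2}. If $\tau_*$ is small, the sum over $i$ and over both signs is less than $1$. So there is $c\in\mathcal C$ with
\[
m_i^+(c)-m_i^-(c)>1\qquad\text{for all }i.
\]
Both families of sets shrink to the interior point $((0,c),0)$ of $\Omega_0$. Hence $u$ has no continuous representative, and Theorem \ref{t3} is proved. \qed

\begin{remark}[Step two]
For $N=2$ the same proof works in a group of step two. Take $y'\in\R^3$, $P(y')=y'$, $D=1$ and $n=3$. Let $W_+$, $W_-$ and $\R e_*$ be the three coordinate axes, and centre $\Sigma^\pm$ at unit vectors $y'\in W_\pm$. Then replace $2+\kappa$ by $3+\kappa$ throughout, with $\kappa=q-3-3(1+\gamma)$.
\end{remark}

\end{document}
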